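\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbf L}
\newcommand{\UU}{\mathbf U}
\newcommand{\Fol}{\mathcal F}
\newcommand{\Bad}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{Draws and the $e$-cutoff in the percolation game on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each site of $\ZZ^d$ is a trap with probability $p$, a target with probability $q$, and open otherwise. Two players move a token in turn along the positive coordinate directions. Holroyd, Marcovici and Martin proved that this game has no draws for $d=2$, and conjectured that draws occur for $d\ge3$. We treat the game as an order reversing dynamical system and prove the conjecture, together with its analogue for every set of moves whose convex hull lies in a hyperplane missing the origin and is not centrally symmetric. We then find the whole phase diagram in high dimension, where the dynamics is a random perturbation of an exponential linear map. Put $c=d(1-p-q)(1-q)^{d-1}$. For large $d$, draws have probability zero if $c\le e-d^{-1/7}$ and positive probability if $c\ge e+d^{-1/7}$. Their asymptotic probability is given by the orbit of period two of $z\mapsto e^{-cz}$.
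\end{abstract}

\section{Introduction}
A game which may last forever can be solved backwards from a distant horizon. One declares a winner there and computes the outcomes of earlier positions, one move at a time. This is a dynamical system, and it reverses order, because what is good for one player is bad for the other. If it forgets the declaration, then the game has a winner. If it remembers the declaration however far the horizon is moved, then the game is a draw. The absence of draws is thus a question about a \emph{global attractor}.

Gamarnik, Nowicki and \'Swirszcz \cite{GNS} studied such a question for the maps $F\mapsto\exp(-\Psi F)$, with $\Psi$ a positive linear operator, in connection with matchings in random graphs. They enclosed all trajectories between the even and the odd iterates of a constant function. From $ye^{-y}\le1/e$ they deduced that the second iterate is a contraction when $\|\Psi\|<e$. This extended the $e$-cutoff of Karp and Sipser \cite{KS}.

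We carry this idea to a game on a lattice. There the options of a player have common futures, and no recursion for distributions closes. We apply the exponential map instead to local averages of a single random configuration. It then holds up to rare errors, and the work consists in showing that the errors do not accumulate over an infinite time.

\subsection*{Definitions and main result}
Let $S\subset\ZZ^d$ be a finite set of \emph{moves}. We always assume that some linear form $\ell$ equals $1$ on $S$. The board is the group generated by $S$, the integer $\ell(x)$ is the \emph{level} of the site $x$, and the sites $x+s$, $s\in S$, are its \emph{children}. We write $S_n$ for the set of sums of $n$ moves. The \emph{standard lattice} is the case $S=\{e_1,\dots,e_d\}$.

Let $p,q\ge0$ and $p+q<1$. The sites are independently \emph{traps}, \emph{targets} or \emph{open}, with probabilities $p$, $q$ and $1-p-q$. A token starts at the origin, whose own type is ignored. Two players, who see the whole board, move it alternately to a child of its position. A player who moves to a trap loses, and one who moves to a target wins. Let $\theta$ be the probability of a \emph{draw}, that is, that neither player can force a win.

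For $c>0$ put
\[
T(z)=e^{-cz},\qquad L=\lim_nT^{2n}(0),\qquad U=\lim_nT^{2n+1}(0).
\]
For $c=\infty$ put $L=0$ and $U=1$. The result has three parts:
\begin{itemize}
\item Theorem~\ref{thm:draws} concerns a fixed dimension. Draws exist whenever $\conv S$ has no centre of symmetry and $p+q$ is small.
\item Theorem~\ref{thm:cutoff} is the main one. On the standard lattice of high dimension, draws appear where $T$ loses its attracting fixed point.
\item Theorem~\ref{thm:examples} specializes these to particular games.
\end{itemize}

\subsection*{Applications to the conjecture of Holroyd, Marcovici and Martin}
The game is the \emph{percolation game} of \cite{HMM}. It is shown there that $\theta=0$ on the standard lattice $\ZZ^2$ whenever $p+q>0$. Further planar games are treated in \cite{BKPR}. In higher dimensions \cite{HMM} obtains draws, for $q=0$ and small $p$, on certain other directed graphs, such as the even sublattice of $\ZZ^d$. On those graphs the recursion is a reversible dynamics for a hard-core model in dimension $d-1$, and multiple Gibbs measures give draws. Bounds on the critical fugacity, such as that of Hadas and Peled \cite{HP}, then give ranges of $p$.

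This reduction is not available on the standard lattice, and \cite{HMM} conjectures that draws occur there too for all $d\ge3$. We know of no earlier proof for any $d\ge3$.

\begin{thm}[\textbf{Existence of draws}]\label{thm:draws}
If $\conv S$ is not centrally symmetric, then $\theta\ge1-C(p+q)$ for a constant $C=C(S)$. In particular, on the standard lattice of any dimension $d\ge3$, draws have positive probability for all sufficiently small $p+q$.
\end{thm}

The new point in Theorem~\ref{thm:draws} is geometric and short: two consecutive moves satisfy the erosion criterion of Toom \cite{Toom} when $\conv S$ is not symmetric. From there one could finish with Toom's stability theorem. That theorem concerns a fixed rule with sufficiently small noise, and it does not locate the transition. In the next result the fraction of open sites may be as small as about $e/d$.

\begin{thm}[\textbf{The $e$-cutoff for the game}]\label{thm:cutoff}
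On the standard lattice put
\[
c=d(1-p-q)(1-q)^{d-1}.
\]
There is $d_0$ such that for all $d\ge d_0$ and all $p,q$:
\begin{enumerate}
\item if $c\le e-d^{-1/7}$, then $\theta=0$;
\item if $c\ge e+d^{-1/7}$, then $\theta>0$.
\end{enumerate}
If $d\to\infty$ and $c\to c_*\in(e,\infty]$, then $\theta/(1-q)^d\to U-L$, evaluated at $c_*$.
\end{thm}

The value $e$ is the one known for the game on a Poisson Galton--Watson tree \cite{KS,HM}. On the lattice, counting open paths excludes draws only for $c<1$. We do not expect the exponent $1/7$ to be optimal, and we do not prove that there is only one transition inside the window.

\subsection*{Outline of the paper}
\begin{itemize}
\item In Section~\ref{sec:general} we write the game as an order reversing map and identify $\theta$ with the gap between two limit functions.
\item We prove a quantitative version of Toom's theorem for dependent errors (Proposition~\ref{prop:stability}) and deduce Theorem~\ref{thm:draws}.
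\item In Section~\ref{sec:average} we show that local averages follow the exponential linear map. Below $e$ we use the contraction of the second iterate. Above $e$ we show that the orbit of period two survives the errors.
\item Section~\ref{sec:examples} contains the examples.
\end{itemize}

\section{The dynamics of the game for a general set of moves}\label{sec:general}
We generate the board from independent Bernoulli variables $\tau(x)$ and $\omega(x)$, with means $q$ and $(1-p-q)/(1-q)$. A site is a target if $\tau=1$, and it is open if $\tau=0$ and $\omega=1$. Put
\[
b(x)=\prod_{s\in S}(1-\tau(x+s)),\qquad \xi=\omega b,\qquad
\lambda=\E\xi(x)=(1-p-q)(1-q)^{|S|-1}.
\]
Let $\Fol_t$ be generated by $\omega$ on the levels $\ge t$ and by $\tau$ on the levels $\ge t+1$. The restriction of $\xi$ to level $t$ is $\Fol_t$-measurable and independent of $\Fol_{t+1}$.

\subsection*{Monotonicity properties}
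For a function $\alpha$ on the board with values in $\{0,1\}$ define
\[
\GG\alpha(x)=\prod_{s\in S}\bigl(1-\xi(x+s)\alpha(x+s)\bigr),\qquad \alpha_n=\GG^n\mathbf 0 .
\]
The map $\GG$ reverses order, and $\alpha_0=\mathbf 0$, $\alpha_1=\mathbf 1$. Hence, as in \cite{GNS}, there are monotone limits
\[
\alpha_{2n}\uparrow\LL,\qquad\alpha_{2n+1}\downarrow\UU,\qquad\LL\le\UU .
\]
Since $\GG$ is local, $\GG\LL=\UU$ and $\GG\UU=\LL$. The value $\alpha_n(x)$ depends only on $\xi$ on the levels $\ell(x)+1,\dots,\ell(x)+n$. All these fields are stationary, and we omit the site in their expectations.

\begin{prop}[\textbf{Criterion for draws}]\label{prop:criterion}
$\theta=(1-q)^{|S|}(\E\UU-\E\LL)$.
\end{prop}
\begin{proof}
For odd $n$ let $A_n(x)$ say that the player to move from $x$ cannot force a win within $n$ moves. For even $n$ let it say that the opponent can force a win within $n$ moves. Then $A_0$ never holds. Also $A_{n+1}(x)$ holds exactly when no child of $x$ is a target and $A_n$ fails at every open child. By induction the indicator of $A_n$ is $b\alpha_n$.

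As $S$ is finite, a win which can be forced can be forced in boundedly many moves. So the indicator of a draw is $b(\UU-\LL)(0)$. Finally, $b(0)$ is independent of $\Fol_1$.
\end{proof}

\subsection*{Stability under sparse errors}
Let $\Sigma\subset\ZZ^d$ be a finite set of \emph{steps} and let $\ell'$ be a linear form equal to $1$ on $\Sigma$. Let $\Lambda$ be the group generated by $\Sigma$, with the word metric of $\Sigma\cup(-\Sigma)$. Let $V(\rho)$ be the number of points in a ball of radius $\rho$.

Suppose that $h_1,\dots,h_k$ are linear forms with $\sum_gh_g=0$ and $|h_g|\le H$ on $\Sigma$, where $H\ge2$. Put
\[
K=65(H+1),\quad A=(H+2)(2K+124),\quad \rho_0=1,\quad\rho_{n+1}=2^{n+1}A\rho_n,
\]
\[
\Gamma=\prod_{j\ge0}V(K\rho_j)^{2^{-j}} .
\]
The product is finite because $V$ grows polynomially.

The forms $h_g$ in the next statement are Toom's device. The use of a hierarchy of scales follows G\'acs and Reif \cite{GR} and Bramson and Gray \cite{BG}. We give the proof because we need the dependence on $d$.

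\begin{prop}[\textbf{Stability}]\label{prop:stability}
Let $\Bad$ and $E$ be random subsets of $\Lambda$, with $\ell'$ bounded above on $\Bad$. Assume:
\begin{enumerate}
\item[(a)] for every $x\in\Bad\setminus E$ and every $g$ there is $s\in\Sigma$ with $x+s\in\Bad$ and $h_g(s)\ge2$;
\item[(b)] $\pr(X\subset E)\le\varepsilon^{|X|}$ for every finite set $X$ whose points are at mutual distances greater than $20$.
\end{enumerate}
Then $\pr(0\in\Bad)\le2\Gamma^2\varepsilon$.
\end{prop}
\begin{proof}
Put $E_0=E$. Let $E_{n+1}$ consist of those $x\in E_n$ for which some $x'\in E_n$ satisfies $60\rho_n<\dist(x,x')\le10\rho_{n+1}$.

By induction, if $x\in E_n$ then $E$ contains a set of $2^n$ points, within $20\rho_n$ of $x$ and at mutual distances greater than $20$. This set belongs to a deterministic family of $N_n$ sets, where $N_0=1$ and $N_n\le N_{n-1}^2V(10\rho_n)$. Both $N_n$ and $V(K\rho_n)$ are at most $\Gamma^{2^n}$. Hence
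\[
\pr\bigl(\dist(0,E_n)\le K\rho_n\bigr)\le(\Gamma^2\varepsilon)^{2^n}.
\]
We may assume $\Gamma^2\varepsilon\le1/2$, and then these bounds sum to at most $2\Gamma^2\varepsilon$. It remains to show that $0\notin\Bad$ if $\dist(0,E_n)>K\rho_n$ for all $n$.

Call $x$ \emph{$n$-clear} if $\dist(x,E_j)>K\rho_j$ for all $j<n$. Put $v_n=1+2^{-n}$. An \emph{$(n,g)$-jump} from $x$, of length $m$, leads to an $n$-clear point $y\in\Bad$ such that
\[
y-x\text{ is a sum of $m$ steps},\qquad\rho_n\le m\le2\rho_n,\qquad h_g(y-x)\ge v_nm .
\]

\emph{Claim. If $x\in\Bad$ is $n$-clear and $\dist(x,E_n)>5\rho_n$, then for every $g$ there is an $(n,g)$-jump from $x$.}

Applied at $x=0$ for all $n$, the claim contradicts the boundedness of $\ell'$ on $\Bad$, which finishes the proof. For $n=0$ the claim is (a). Assume it for $n$, and let $x$ satisfy its hypothesis for $n+1$.

Let $D$ be the set of points of $E_n$ within $5\rho_{n+1}$ of $x$. None of them is in $E_{n+1}$, so $D$ has diameter at most $60\rho_n$. Fix $w\in D$. (If $D$ is empty, ignore all conditions on $w$ below.) We use chains of jumps of order $n$ from $x$, of total length at most $2\rho_{n+1}$. Their points are $n$-clear and farther than $K\rho_n$ from $E_n\setminus D$. Such a chain can therefore be continued, with any index, whenever its last point is farther than $65\rho_n$ from $w$.

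Make $(n,g)$-jumps until the total length is at least $\rho_{n+1}$, with one exception. The first time the chain is at a point $z$ within $(K+60)\rho_n$ of $w$, insert a detour. Here $z$ may be $x$ or the intended last point. In all cases $\dist(z,w)>K\rho_n$.

The detour consists of $(n,g')$-jumps for a single index $g'$, and ends once its length exceeds $(2K+120)\rho_n$. We show that for some $g'$ it stays farther than $65\rho_n$ from $w$. If the attempt with index $g'$ comes within $65\rho_n$ of $w$ after length $m$, then $m\ge\dist(z,w)-65\rho_n$, and
\[
h_{g'}(w-z)\ge m-65H\rho_n\ge\dist(z,w)-K\rho_n>0 .
\]
This cannot hold for all $g'$, since the forms sum to zero.

The detour has length at most $(2K+122)\rho_n$. At its end $\ell'$ exceeds $\ell'(w)+(K+60)\rho_n$. So this point and all later ones are farther than $(K+60)\rho_n$ from $w$, and no second detour is needed.

The last point $y$ of the chain is farther than $K\rho_n$ from $D$, hence $(n+1)$-clear. The total length $m$ lies between $\rho_{n+1}$ and $\rho_{n+1}+(2K+124)\rho_n\le2\rho_{n+1}$. Finally
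\[
h_g(y-x)\ge v_nm-(H+2)(2K+122)\rho_n\ge v_nm-2^{-n-1}\rho_{n+1}\ge v_{n+1}m .\qedhere
\]
\end{proof}

\begin{rem}\label{rem:Gamma}
On the standard lattice, with $\Sigma=S$ or $\Sigma=S_2$, we have
\[
V(\rho)\le\min\{(4\rho+1)^d,\ (2d+1)^{2\rho}\}.
\]
Since $\log(K\rho_j)=O((j+1)\log H+j^2)$, the first bound gives $\log\Gamma=O(d\log H)$. For fixed $H$, the second bound and dominated convergence give $\log\Gamma=o(d)$ as $d\to\infty$.\qed
\end{rem}

\subsection*{Moves without a centre of symmetry}
\begin{lem}\label{lem:forms}
If $Q=\conv S$ is not centrally symmetric, there are linear forms $h_s$, $s\in S$, with $\sum_sh_s=0$ and $h_s\ge2$ on $s+Q$.
\end{lem}
\begin{proof}
Suppose that $y$ belongs to all the sets $s+Q$. Then $y-S\subset Q$, so $y-Q\subset Q$. Reflecting once more gives $Q\subset y-Q$, and $Q$ is symmetric.

Hence the compact convex set $\prod_s(s+Q)$ misses the diagonal of $(\mathbb R^d)^S$. Separating them, we get linear forms $\varphi_s$ with sum zero such that the numbers $m_s=\min_{s+Q}\varphi_s$ have a positive average $\bar m$. As $\ell=2$ on $s+Q$, we may take
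\[
h_s=\frac2{\bar m}\Bigl(\varphi_s-\frac{m_s-\bar m}2\,\ell\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:draws}]
Take $\Sigma=S_2$, $\ell'=\ell/2$ and the forms of Lemma~\ref{lem:forms}. Fix an odd $N$. Let $\Bad$ be the set of $x\in\Lambda$ with $n=N-\ell(x)\ge1$ and $\alpha_n(x)=0$. Let $x\in E$ if $\xi$ vanishes somewhere on $x+S_2$.

This last event depends only on $\omega$ on $x+S_2$ and on $\tau$ on $x+S_3$. So (b) holds by independence, with $\varepsilon=|S_2|(1-\lambda)$.

Let $x\in\Bad\setminus E$. Then $n\ge3$, and $\alpha_{n-1}(x+s')=1$ for some $s'\in S$. Since $\xi=1$ on $x+S_2$, this forces $\alpha_{n-2}(x+s'+s)=0$ for every $s\in S$. As $h_s(s'+s)\ge2$, condition (a) holds.

Letting $N\to\infty$ in Proposition~\ref{prop:stability} gives $\E\UU\ge1-2\Gamma^2\varepsilon$. From $\LL=\GG\UU$ we get $\E\LL\le1-\lambda\E\UU$. Since $1-\lambda\le|S|(p+q)$, Proposition~\ref{prop:criterion} gives the bound on $\theta$. A simplex with at least three vertices is not centrally symmetric.
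\end{proof}

\section{The linear part is the average over the coordinate directions}\label{sec:average}
From now on the lattice is standard, so $c=d\lambda$, and $d$ is large. Put
\[
\Psi F(x)=\frac1d\sum_{i=1}^dF(x+e_i),\qquad f_n=\Psi\alpha_n,\qquad
\gamma=d^{-1/7},\qquad\delta=d^{-3/10}.
\]
Note that $\delta=o(\gamma^2)$ and $\E f_n=\E\alpha_n$. We shall see that $f_{n}$ is close to $\Psi T(f_{n-1})$. In the variable $F=T(f)$ this is the map $F\mapsto\exp(-c\Psi F)$ of \cite{GNS}.

\subsection*{The action on constants}
Let $M$ be the fixed point of $T$. The first assertion below is the estimate of \cite{GNS}.

\begin{lem}\label{lem:scalar}
On $[0,\infty)$ we have $0\le(T^2)'\le c/e$. Moreover:
\begin{enumerate}
\item if $c\le e$, then $1-cM\ge(e-c)/(2e)$;
\item if $e\le c\le100$, then $cM-1\ge(c-e)/200$;
\item if $c>e$, then $L<M<U$, and $T^2(z)<z$ for $L<z<M$.
\end{enumerate}
\end{lem}
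\begin{proof}
We have $(T^2)'(z)=cye^{-y}$ with $y=cT(z)$, which gives the first assertion. The number $y=cM$ solves $ye^y=c$. The derivative of $ye^y$ is at most $2e$ on $[0,1]$, and at most $2ye^y$ for $y\ge1$. This gives (1) and (2).

The formula for $(T^2)'$ shows that it equals $1$ at most twice, so $T^2$ has at most three fixed points. For $c>e$ its slope at $M$ is $(cM)^2>1$. So $T^2(z)<z$ just to the left of $M$, while $T^2(0)>0$. Thus the least fixed point $L$ is smaller than $M$, and the three fixed points are $L$, $M$ and $U=T(L)$. This proves (3).
\end{proof}

\subsection*{Local averages follow the exponential map}
Call $X_1,\dots,X_m$ a \emph{read-$k$ family} if they are functions of independent variables, each of which is used by at most $k$ of the $X_i$. For nonnegative $X_i$, Finner's inequality \cite{Finner} states that
\begin{equation}\label{eq:Finner}
\E\prod_iX_i\le\prod_i(\E X_i^k)^{1/k}.
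\end{equation}
Together with Hoeffding's lemma it gives, for $X_i\in[0,1]$, $a>0$ and either sign (see also \cite{GLSS}),
\begin{equation}\label{eq:tail}
\pr\Bigl(\pm\sum_i(X_i-\E X_i)\ge am\Bigr)\le e^{-2a^2m/k}.
\end{equation}
All our read-$k$ families come from one observation: a site of $x+S_j$ belongs to $x+e_i+S_{j-1}$ for at most $j$ indices $i$.

Let $\pi(m)$ be the probability that $\xi$ vanishes at $m$ given children of a site. It is nonincreasing in $m$, and
\begin{equation}\label{eq:conditional}
\E\bigl[\alpha_{n+1}(x)\mid\Fol_{\ell(x)+2}\bigr]=\pi(df_n(x)).
\end{equation}

\begin{lem}\label{lem:Poisson}
Always $\pi(m)\le e^{-\lambda m/2}$. If $C$ is fixed and $1\le c\le C$, then $|\pi(m)-e^{-\lambda m}|\le\delta$ for all $m\le d$ and large $d$.
\end{lem}
\begin{proof}
The values of $\xi$ at the children form a read-$2$ family, so \eqref{eq:Finner} gives the first bound.

If $c\ge1$, then $(1-q)^{d-1}\ge1/d$, so $q\le\log d/(d-1)$. Any $j$ children of a site have together $jd-\binom j2$ children. So $\xi=1$ at all $j$ of them with probability $\lambda^j(1-q)^{-\binom j2}$. For $j\le J=\lceil\log d\rceil$ this is $\lambda^j(1+O(qj^2))$.

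Expand both $\pi(m)$ and $(1-\lambda)^m$ by inclusion and exclusion, and truncate at order $J$ by the Bonferroni inequalities. As $\binom mj\lambda^j\le C^j/j!$, the two differ by $O(q)+O(C^J/J!)=O(d^{-1}\log d)$. Finally $(1-\lambda)^m=e^{-\lambda m}+O(1/d)$.
\end{proof}

We say that there is a \emph{fault of index $n\ge1$} at $x$ if
\[
\bigl|f_n(x)-\Psi[\pi(df_{n-1})](x)\bigr|>\delta .
\]

\begin{lem}\label{lem:fault}
A fault of index $n$ at $x$ is determined by $\Fol_{\ell(x)+3}$, by $\omega$ on $x+S_2$ and by $\tau$ on $x+S_3$. Its conditional probability given $\Fol_{\ell(x)+3}$ is at most
\[
\varepsilon_0=2e^{-2\delta^2d/3}=2\exp(-\tfrac23d^{2/5}).
\]
If $1\le c\le C$ and there is no such fault, then
\begin{equation}\label{eq:step}
|f_n(x)-\Psi T(f_{n-1})(x)|\le2\delta .
\end{equation}
\end{lem}
\begin{proof}
The values of $\alpha_{n-1}$ on $x+S_2$ are $\Fol_{\ell(x)+3}$-measurable. Given this $\sigma$-field, $\alpha_n(x+e_i)$ is a function of $\omega$ on $x+e_i+S$ and of $\tau$ on $x+e_i+S_2$. These $d$ variables form a read-$3$ family, with means given by \eqref{eq:conditional}. Apply \eqref{eq:tail} and Lemma~\ref{lem:Poisson}.
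\end{proof}

\subsection*{Below the cutoff}
The contraction shows only that draws are rare. To exclude them, we use that a draw persists at all later levels, while an atypical average has a local cause.

\begin{prop}[\textbf{Global attractor}]\label{prop:below}
If $c\le e-\gamma$, then $\LL=\UU$ almost surely.
\end{prop}
\begin{proof}
Put $W=\UU-\LL$ and $\Delta=\E W$. If $W(x)=1$, then $\xi$ vanishes at all children where $\LL=1$, and some other child has $W=\xi=1$. In particular, for every $n$,
\begin{equation}\label{eq:persist}
W(x)\le\sum_{y\in x+S_n}W(y).
\end{equation}
The field $\xi$ is increasing in $(\omega,1-\tau)$. So by Harris' inequality \cite{Harris}, the event that $\xi=1$ at one child is negatively correlated with the event that $\xi$ vanishes at a given set of children. Condition on $\Fol_2$, and use $\LL\ge\alpha_n$ for even $n$. This gives
\begin{equation}\label{eq:Delta}
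\Delta\le\lambda\sum_{j=1}^d\E\bigl[\pi(df_n(0))\,W(e_j)\bigr]\qquad(n\text{ even}).
\end{equation}
In particular $\Delta\le c\Delta$, which settles the case $c<1$.

Let $c\ge1$ and $n=2\lceil3\gamma^{-1}\log d\rceil$. With probability at least $1-nd^n\varepsilon_0$ there is no fault of index $j$ in $S_{n-j}$, for any $1\le j\le n$. On this event put $r_j=\max_{S_{n-j}}|f_j-M|$, so that $r_0\le1$.

The map $T$ is monotone and $c$-Lipschitz, and $\Psi$ is an average. Using \eqref{eq:step} twice and Lemma~\ref{lem:scalar}, we get
\[
r_{j+2}\le\frac ce\,r_j+2\delta(1+c)\le\Bigl(1-\frac\gamma e\Bigr)r_j+8\delta .
\]
Hence $|f_n(0)-M|\le1/d+8e\delta/\gamma=o(\gamma)$. By Lemmas~\ref{lem:scalar} and~\ref{lem:Poisson},
\[
c\,\pi(df_n(0))\le cM+o(\gamma)\le1-\gamma/6 .
\]

So the event $R=\{c\,\pi(df_n(0))>1-\gamma/6\}$ has probability at most $nd^n\varepsilon_0$. It depends only on $\xi$ on the levels up to $n+1$. It is therefore independent of $W(y)$ for $y\in S_{n+1}$. By \eqref{eq:persist} and \eqref{eq:Delta},
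\[
\Delta\le(1-\gamma/6)\Delta+c\,d^n\,\pr(R)\,\Delta .
\]
Since $n\log d=O(d^{1/7}\log^2d)$, we have $cnd^{2n}\varepsilon_0=o(\gamma)$. Thus $\Delta=0$.
\end{proof}

\subsection*{Above the cutoff}
A small proportion of the directions has little effect on an average. So an average can be on the wrong side of the orbit of period two only if the same is true at many children. This is enough for Proposition~\ref{prop:stability}.

\begin{prop}[\textbf{Persistence of period two}]\label{prop:above}
Let $C$ be fixed and $1\le c\le C$. Suppose that $0\le l<u\le1$ and
\begin{equation}\label{eq:margin}
T(u)\le l-4\delta,\qquad T(l)\ge u+4\delta .
\end{equation}
Then for $d\ge d_0(C)$ we have $\E\LL\le l+2\varepsilon_0$ and $\E\UU\ge u-2\varepsilon_0$.
\end{prop}
\begin{proof}
Fix $N$, and give each site $x$ of level at most $N$ the index $n=N-\ell(x)$. Call $x$ \emph{wrong} if $n$ is even and $f_n(x)>l$, or if $n$ is odd and $f_n(x)<u$. Sites of index $0$ or $1$ are never wrong. Call $x$ \emph{faulty} if it has a fault of index $n$. Let $\Bad$ consist of the sites which are wrong but not faulty. Let $E$ consist of the sites with more than $\delta d$ faulty children.

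Suppose that $x$ is not faulty and has at most $2\delta d$ wrong children. By \eqref{eq:step}, $f_n(x)\le T(u)+4\delta$ for even $n$, and $f_n(x)\ge T(l)-4\delta$ for odd $n$. So $x$ is not wrong. It follows that every $x\in\Bad\setminus E$ has more than $\delta d$ children in $\Bad$.

Divide the directions into $k=\lceil2/\delta\rceil$ groups $G_g$, each of size at most $\delta d$. Put $\Sigma=S$ and
\[
h_g(x)=2\Bigl(\ell(x)-k\sum_{i\in G_g}x_i\Bigr).
\]
These forms sum to zero, and we may take $H=2k$. For each $g$, a site of $\Bad\setminus E$ has a child in $\Bad$ in a direction $i\notin G_g$, and $h_g(e_i)=2$. This is (a).

By Lemma~\ref{lem:fault}, given $\Fol_{\ell(x)+4}$ the faults at the children of $x$ form a read-$4$ family. Apply \eqref{eq:Finner} to each set of more than $\delta d$ children:
\[
\pr(x\in E\mid\Fol_{\ell(x)+4})\le\varepsilon:=2^d\varepsilon_0^{\delta d/4}=\exp\bigl(O(d)-\tfrac16d^{11/10}\bigr).
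\]
Sites of one level $t$ at mutual distances greater than $20$ use disjoint variables outside $\Fol_{t+4}$, so these events are conditionally independent for them. Membership in $E$ at higher levels is $\Fol_{t+4}$-measurable. Conditioning level by level, from the lowest, gives (b).

By Remark~\ref{rem:Gamma}, $\log\Gamma=O(d\log d)$, so $2\Gamma^2\varepsilon\le\varepsilon_0$. The origin is thus wrong with probability at most $2\varepsilon_0$, for every $N$. Let $N\to\infty$ through the even and through the odd integers.
\end{proof}

When $c$ is of order $d$, even one direction may matter, and this argument fails. We then use, as in Theorem~\ref{thm:draws}, the freedom of a player to choose a direction.

\begin{prop}[\textbf{Large $c$}]\label{prop:large}
Uniformly in $c\ge100$, as $d\to\infty$,
\[
\E\LL\le e^{-c/16}+o(1),\qquad\E\UU\ge1-ce^{-c/16}-o(1).
\]
\end{prop}
\begin{proof}
Divide the directions into three groups $G_g$, each of size at least $d/4$. Take $\Sigma=S_2$, $\ell'=\ell/2$ and
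\[
h_g(x)=2\Bigl(3\sum_{i\in G_g}x_i-\ell(x)\Bigr).
\]
The forms sum to zero, $H=8$, and $h_g(e_i+e_j)\ge2$ whenever $i\in G_g$.

Fix an odd $N$. Call a site $x$ of even level, with index $n=N-\ell(x)\ge1$, \emph{good} if for some $g$ at least half of the $i\in G_g$ have $\alpha_n(x+e_i)=1$. Sites of index $1$ are good. Let $\Bad$ consist of the sites of even level below $N$ which are not good. Let $x\in E$ if $x\in\Bad$ although, for some $g$, all the sites $x+e_i+e_j$ with $i\in G_g$, $1\le j\le d$, are good. Then (a) holds by definition.

Condition on $\Fol_{\ell(x)+4}$, which determines the good sites of $x+S_2$. Suppose that a group $G_g$ as above exists, and fix one. Each of the sites $y=x+e_i+e_j$, $i\in G_g$, has $df_{n-2}(y)\ge d/8$. By \eqref{eq:conditional} and Lemma~\ref{lem:Poisson}, $\alpha_{n-1}(y)=1$ with probability at most $e^{-c/16}$, independently of $\xi(y)$. So for $i\in G_g$,
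\[
\pr\bigl(\alpha_n(x+e_i)=0\mid\Fol_{\ell(x)+4}\bigr)\le d\lambda e^{-c/16}=ce^{-c/16}\le\tfrac14 .
\]
Conditionally, $\alpha_n(x+e_i)$ depends only on $\omega$ and $\tau$ on the sets $x+e_i+S_j$, $j\le3$. These variables form a read-$4$ family. By \eqref{eq:tail}, the conditional probability of $x\in E$ is at most $\varepsilon=e^{-d/128}$. Condition (b) follows level by level, as in the previous proof.

Here $\log\Gamma=o(d)$, so $\pr(0\in\Bad)\le e^{-d/128+o(d)}$ for every odd $N$. Applying \eqref{eq:conditional} to $\alpha_{N+1}(0)$ and letting $N\to\infty$, we obtain
\[
\E\LL\le e^{-c/16}+e^{-d/128+o(d)} .
\]
Finally $\UU=\GG\LL$ gives $\E\UU\ge1-c\,\E\LL$, and $c\le d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
By Proposition~\ref{prop:criterion} it is enough to study $\E\UU-\E\LL$. Part (1) is Proposition~\ref{prop:below}. Proposition~\ref{prop:large} gives part (2) for $c\ge100$, and also the limit for $c_*=\infty$.

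Let $e+\gamma\le c\le100$. By Lemma~\ref{lem:scalar}, $-T'(M)=cM\ge1+\gamma/200$. Also $0\le T''\le10^4$ on $[0,\infty)$. Put $w=\gamma/(2\cdot10^6)$, $l=M-w$ and $u=M+w$. Taylor's formula gives
\[
T(u)\le l-w\gamma/400,\qquad T(l)\ge u+w\gamma/200 .
\]
As $\delta=o(\gamma^2)$, condition \eqref{eq:margin} holds. Proposition~\ref{prop:above} yields $\E\UU-\E\LL\ge2w-4\varepsilon_0>0$.

It remains to treat $c\to c_*\in(e,\infty)$. Let $T,L,M,U$ now refer to $c_*$. By Lemma~\ref{lem:fault} and induction, $\E|f_n(0)-T^n(0)|\to0$ for each fixed $n$. Since $\alpha_{2n}\le\LL\le\UU\le\alpha_{2n+1}$, we get
\[
\limsup_{d\to\infty}(\E\UU-\E\LL)\le U-L .
\]
For the converse take $l\in(L,M)$. By Lemma~\ref{lem:scalar}(3), every $u$ slightly smaller than $T(l)$ satisfies $T(u)<l$. So \eqref{eq:margin} holds for large $d$, and the lower limit is at least $u-l$. Let $u\uparrow T(l)$ and then $l\downarrow L$.
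\end{proof}

\section{Examples}\label{sec:examples}
We consider the game without targets, the game with a fixed density of traps, and a family of other moves. The second includes the case $p=0$, called the target game in \cite{HMM}.

\begin{thm}\label{thm:examples}\ \\
\textbf{The trapping game, $q=0$.} On the standard lattice of large dimension there are almost surely no draws if $1-p\le(e-d^{-1/7})/d$, and draws have positive probability if $1-p\ge(e+d^{-1/7})/d$. If $d(1-p)\to\infty$, then $\theta\to1$.

\noindent\textbf{A fixed density of traps.} On the standard lattice fix $p\in[0,1)$ and a real number $a$, and let
\[
q=\frac{\log d+\log(1-p)-a}d .
\]
If $a<1$, then $\theta=0$ for large $d$. If $a>1$, then $d\theta\to e^a(U-L)/(1-p)$, with $L$ and $U$ evaluated at $c=e^a$.

\noindent\textbf{Moves in several coordinates.} Let $1\le j<d$, and let a move increase $j$ distinct coordinates by one. If $d\ne2j$, then draws have positive probability for all sufficiently small $p+q$.
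\end{thm}
\begin{proof}
In the first case $c=d(1-p)$. In the second, $d(1-q)^d\to e^a/(1-p)$ and $c\to e^a$. Both statements follow from Theorem~\ref{thm:cutoff}.

In the third case a centre of symmetry of $\conv S$ would be the barycentre $(j/d,\dots,j/d)$. The reflection of a vertex in it has coordinates $2j/d$ and $2j/d-1$, and is a vertex only if $d=2j$. Apply Theorem~\ref{thm:draws}.
\end{proof}

\begin{rem}
The symmetry hypothesis in Theorem~\ref{thm:draws} cannot simply be dropped: the standard lattice $\ZZ^2$ has a symmetric hull and no draws \cite{HMM}. It is not necessary for draws in the trapping game either, as the even sublattices of \cite{HMM} show. Our method says nothing about symmetric hulls.\qed
\end{rem}

\end{document}
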